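\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\MM}{\mathcal{P}}
\newcommand{\pless}{\preccurlyeq}
\newcommand{\pmore}{\succcurlyeq}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A three-series theorem for random sums on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\TT$ be an arbitrary rooted tree and let $(X_v)_{v\in\TT}$ be independent real random variables with arbitrary laws. We determine when, almost surely, the series
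\[
\sum_{v\in\xi}X_v
\]
converges along all rays $\xi$ of $\TT$ simultaneously. This happens if and only if, for some probability measure on the boundary, three explicit numerical series converge along every ray. For a single ray this is Kolmogorov's theorem. The same series characterize uniform convergence and boundedness, and they give the expected supremum up to universal constants. In the spherically symmetric case the uniform measure suffices. As an application, we characterize the uniform convergence of random wavelet series whose coefficients have an arbitrary symmetric law at each scale.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Random sums on trees}
Let $\TT$ be a countable tree with root $\rho$. We write $u\pless v$ if $u$ lies on the path from $\rho$ to $v$, and $|v|$ for the generation of $v$. A vertex may have infinitely many children. We assume that it has at least one; this is no restriction, since a leaf can be prolonged by vertices carrying zero summands. A \emph{ray} is an infinite path starting at $\rho$, viewed as a set of vertices, and $\partial\TT$ is the set of rays. A \emph{segment} is a set of the form $\{w: u\pless w\pless v\}$.

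Given independent real random variables $X=(X_v)_{v\in\TT}$, we consider the series
\begin{equation}\label{series}
\sum_{v\in\xi}X_v,\qquad \xi\in\partial\TT,
\end{equation}
together with
\[
S_v(X):=\sum_{u\pless v}X_u,\qquad M^*(X):=\sup_{v\in\TT}|S_v(X)|.
\]
For one fixed ray, Kolmogorov's three-series theorem decides whether \eqref{series} converges. A tree usually has uncountably many rays, and three questions arise. Does \eqref{series} converge along all of them at once? Does it converge uniformly? Is $M^*(X)$ finite?

For Gaussian summands, Fernique \cite{Fe} characterized boundedness by majorizing measures, before Talagrand \cite{Ta87} did so for all Gaussian processes. Lifshits and Linde \cite{LL} looked for conditions in terms of the weights, and also studied the two-weight sums $\sigma(v)S_v$. Han, Qiu and Wang \cite{HQW} treated summands $X_v\sim N(0,\alpha_{|v|}^2)$. When the number of children is bounded and at least two, they proved that boundedness and uniform convergence are both equivalent to
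\begin{equation}\label{Q}
Q(\alpha):=\sum_{l\ge1}\Big(\frac1l\sum_{k\ge l}\alpha_k^2\Big)^{1/2}<\infty .
\end{equation}

Heavy-tailed summands have been studied for discounted branching random walks, where the tree is a Galton--Watson tree and the summands are rescaled copies of one variable. See Athreya \cite{At}, Aldous and Bandyopadhyay \cite[Open Problem 31]{AB}, A\"id\'ekon, Hu and Shi \cite{AHS}, and Zhang \cite{Zh}, who found the exact moment condition for geometric discounts.

The general theory of suprema gives deterministic two-sided bounds for particular classes of laws: random signs \cite{BL}, laws with regular moments \cite{LTk}, and laws with log-concave tails \cite{HWW}. For arbitrary laws, the decomposition theorems of \cite{BM,Ta21} reduce the question to the supremum of a positive process, and such suprema are described by the covering theorem of Park and Pham \cite{PP}. These results do not provide a formula in terms of the laws. A criterion valid for all symmetric laws is known for random Fourier series \cite[Chapter 7]{Ta21}, after the work of Marcus and Pisier \cite{MP}, and it relies on translation invariance.

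We answer the three questions for every tree and all laws. No assumption is made on degrees, symmetry, moments or regularity of tails.

\subsection{Main results}
Throughout, $c$ and $C$ are positive numerical constants which may change from line to line. For a measure $\mu$ on $\partial\TT$, write $\mu(v):=\mu(\{\xi: v\in\xi\})$. Let $\MM$ be the set of Borel probability measures with $\mu(v)>0$ for all $v$. Set
\[
N_0:=1,\qquad N_n:=\exp(2^{n+4})\quad(n\ge1).
\]
Given $\mu\in\MM$, the \emph{level} $\ell(v)$ of a vertex is the integer $n$ with $N_n\le1/\mu(v)<N_{n+1}$. Each ray is thereby cut into consecutive blocks
\[
B_n(\xi):=\{v\in\xi:\ell(v)=n\},
\]
which may be empty or infinite.

Fix a truncation height $a>0$ and put
\[
\bar X_v:=\max\{-a,\min\{X_v,a\}\},\qquad Y_v:=\bar X_v-\E\bar X_v .
\]
The first series is the series of means $\sum_{v\in\xi}\E\bar X_v$. The second takes the place of the series of variances. For $I\subset\TT$, let
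\begin{align*}
\Lambda_n(I,t)&:=\sum_{v\in I}\log\E\cosh\Big(2^{n+1}\min\Big\{\frac{|Y_v|}{t},1\Big\}\Big),\\
V_n(I)&:=\inf\{t>0:\Lambda_n(I,t)\le2^n\},
\end{align*}
and define
\begin{equation}\label{defV}
V_\mu(\xi):=\sum_{n\ge0}V_n(B_n(\xi)).
\end{equation}
The third series accounts for large jumps. For $0\le n\le n'$, let
\[
J_{n,n'}(\xi):=\inf\Big\{t>0:\sum_{v\in\xi,\ n\le\ell(v)\le n'}\frac{\PP(|Y_v|>t)}{\mu(v)}\le N_n\Big\},
\]
and define
\begin{equation}\label{defJ}
J_\mu(\xi):=\sup\sum_iJ_{n_i,n_i'}(\xi),
\end{equation}
where the supremum is over finite families of disjoint intervals $[n_i,n_i']$. Finally, set
\[
\Phi_\mu(\xi):=V_\mu(\xi)+J_\mu(\xi).
\]
The tail $\Phi^{(k)}_\mu(\xi)$ is obtained by keeping only $n\ge k$ in \eqref{defV} and $n_i\ge k$ in \eqref{defJ}. These quantities depend only on the numbers $\mu(v)$ and the laws of $|Y_v|$ for $v$ on the ray $\xi$.

\begin{theorem}\label{thm-three}
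Let $(X_v)_{v\in\TT}$ be independent real random variables.
\begin{itemize}
\item[(1)] Fix $a>0$. Almost surely the series \eqref{series} converges for every $\xi$ if and only if there is $\mu\in\MM$ such that, for every $\xi$,
\begin{equation}\label{three}
\sum_{v\in\xi}\E\bar X_v\ \text{ converges},\qquad V_\mu(\xi)<\infty,\qquad J_\mu(\xi)<\infty .
\end{equation}
Otherwise, almost surely it diverges for some $\xi$.
\item[(2)] Fix $a>0$ and let $\TT$ be locally finite. Almost surely \eqref{series} converges uniformly in $\xi$ if and only if the series of means converges uniformly and there is $\mu\in\MM$ satisfying \eqref{three} for every $\xi$ and $\lim_k\sup_\xi\Phi_\mu^{(k)}(\xi)=0$.
\item[(3)] We have $M^*(X)<\infty$ almost surely if and only if there are $a>0$ and $\mu\in\MM$ such that
\[
\sum_{v\in\TT}\PP(|X_v|>a)<\infty,\qquad \sup_v|\E S_v(\bar X)|<\infty,\qquad\sup_\xi\Phi_\mu(\xi)<\infty .
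\]
\end{itemize}
\end{theorem}

In particular, for symmetric summands on any tree, boundedness implies convergence along every ray. The quantitative form of the theorem is a majorizing measure theorem for arbitrary laws. Put
\[
\Gamma_1:=\inf_{\mu\in\MM}\ \sup_{\xi\in\partial\TT}\Phi_\mu(\xi),\qquad
\Gamma_2:=\sup_{\mu\in\MM}\int\Phi_\mu\,d\mu .
\]

\begin{theorem}\label{thm-quant}
Let $(X_v)_{v\in\TT}$ be independent, integrable and not all zero, and take
\[
a:=\inf\Big\{t>0:\sum_{v\in\TT}\E(|X_v|-t)_+\le t\Big\}.
\]
If $a=\infty$, then $\E M^*(X)=\infty$. Otherwise, for $i=1,2$,
\[
c\,\E M^*(X)\le a+\sup_v|\E S_v(X)|+\Gamma_i\le C\,\E M^*(X).
\]
\end{theorem}

Thus every measure yields both an upper and a lower bound. Under spherical symmetry there is no measure to look for.

\begin{corollary}\label{cor-sph}
Let $\TT$ be locally finite, and suppose that the number of children of $v$ and the law of $X_v$ depend only on $|v|$. Fix $a>0$, and let $\Phi$ be the constant value of $\Phi_\mu$ for the uniform measure $\mu$. The following are equivalent:
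\begin{itemize}
\item[(1)] almost surely, \eqref{series} converges for every $\xi$;
\item[(2)] almost surely, \eqref{series} converges uniformly;
\item[(3)] the series of means converges and $\Phi<\infty$.
\end{itemize}
For symmetric summands, they are also equivalent to $M^*(X)<\infty$ almost surely.
\end{corollary}

\begin{remark}\label{rem-ex}
The following special cases are verified in the Appendix.
\begin{itemize}
\item[(a)] If $\TT$ is a single ray, Theorem \ref{thm-three}(1) is Kolmogorov's theorem.
\item[(b)] If $X_v\sim N(0,\alpha_v^2)$, then $\Phi_\mu(\xi)<\infty$ if and only if
\[
\sum_n\Big(2^n\sum_{v\in B_n(\xi)}\alpha_v^2\Big)^{1/2}<\infty .
\]
On a regular tree, Corollary \ref{cor-sph} therefore gives back the condition \eqref{Q}.
\item[(c)] On the binary tree, let $X_v=0$ unless $|v|=2^i$ with $i\ge1$. In that case let $X_v$ be symmetric, with $|X_v|=\alpha_i$ with probability $2^{2^{i/2}-2^i}$ and $X_v=0$ otherwise, where $1\ge\alpha_i\downarrow0$. Then $V_\mu<\infty$ for the uniform measure, and $\sum_v\PP(|X_v|>t)<\infty$ for all $t>0$. Yet \eqref{series} converges along every ray if and only if $\sum_i\alpha_i/i<\infty$. So the third series cannot be replaced by the Borel--Cantelli condition.
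\end{itemize}
\end{remark}

We say that a family is \emph{independent along rays} if its restriction to each ray is independent. The upper bounds use nothing more. This gives a comparison theorem of Slepian type for arbitrary laws.

\begin{corollary}\label{cor-comp}
Let $X$ be independent, let $X'$ be independent along rays, and suppose that $X'_v$ has the law of $X_v$ for each $v$. Then $\E M^*(X')\le C\,\E M^*(X)$. Moreover, convergence along every ray, boundedness and, for locally finite trees, uniform convergence pass from $X$ to $X'$.
\end{corollary}

The two-weight problem of \cite{LL} is also covered, for all trees and laws. Let $\sigma:\TT\to(0,\infty)$ be non-increasing along rays, and let $\tilde\sigma(v)$ be the least integer power of $2$ not smaller than $\sigma(v)$. Delete the edges across which $\tilde\sigma$ changes, join the first vertex of each component to a new root, and prolong the leaves. On the resulting tree, put $X^\sigma_v:=\tilde\sigma(v)X_v$ at the old vertices and $X^\sigma_v:=0$ at the new ones.

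\begin{corollary}\label{cor-two}
We have $\sup_v\sigma(v)|S_v(X)|<\infty$ almost surely if and only if $X^\sigma$ satisfies the conditions of Theorem \ref{thm-three}(3).
\end{corollary}

Our last result concerns functions on $\R^d$. Random wavelet series with an arbitrary law at each scale were introduced by Aubry and Jaffard \cite{AJ}. Esser, Jaffard and Vedel \cite{EJV} gave sufficient conditions for continuity, and showed that the answer depends on the law of the coefficients, in contrast with the Marcus--Pisier theorem. The exact condition is the following.

\begin{theorem}\label{thm-wave}
Let $\psi:\R^d\to\R$ be H\"older continuous, compactly supported and not identically zero. Let $(X_{j,k})_{j\ge0,\,k\in\Z^d}$ be independent symmetric random variables whose laws depend only on $j$, and set
\[
F_N(x):=\sum_{j=0}^N\sum_{k\in\Z^d}X_{j,k}\,\psi(2^jx-k),\qquad x\in[0,1)^d .
\]
The following are equivalent:
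\begin{itemize}
\item[(1)] almost surely, $\sup_N\|F_N\|_\infty<\infty$;
\item[(2)] almost surely, $(F_N)$ converges uniformly;
\item[(3)] $\Phi<\infty$ for the $2^d$-ary tree whose summands in generation $j$ have the law of $X_{j,0}$.
\end{itemize}
\end{theorem}

The proofs rest on two observations. For the upper bound, a fixed number of large jumps on one ray is already so unlikely that it pays for a union bound on the next jump. This produces the disjoint intervals in \eqref{defJ}. For the lower bound, on a region where the expected supremum of the remaining sums is almost constant, all sums are small once a single ray has been removed.

Several ideas are borrowed. Using expected suprema as a decreasing potential is the principle of Talagrand's partitioning schemes \cite{Ta21}, and $\Gamma_2$ is modelled on Fernique's functional. The quantity $V_n$ is in the spirit of the formulas of Lata{\l}a \cite{La} and of Hitczenko and Montgomery-Smith \cite{HM} for a single sum. Lemma \ref{lem-tame} is an exhaustion argument of the kind used for packing dimension in \cite{BP}. Cutting a tree along the dyadic level sets of $\sigma$ is a device of Lifshits and Linde.

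\section{The case of bounded centered summands}

In this section $Y=(Y_v)$ is any uniformly bounded centered family, and $V_n$, $J_{n,n'}$, $\Phi_\mu$, $\Gamma_i$ are computed from it by the formulas above. All of them are homogeneous of degree one in $Y$. For a set $R$ of rays, $[R]$ denotes the set of vertices lying on these rays.

\subsection{Classical inequalities and elementary lemmas}

\begin{theorem}[{\cite[Proposition 6.7, Theorems 4.4 and 4.12]{LT}}]\label{thm-LT}
Let $(Y_i)$ be a countable family of independent symmetric variables with $|Y_i|\le b$. Let $H$ be a countable set of finitely supported families $(h_i)$ with $|h_i|\le1$, and let $M:=\sup_{h\in H}|\sum_ih_iY_i|$. Then:
\begin{itemize}
\item[(a)] (Hoffmann-J{\o}rgensen) $\PP(M>2s+b)\le4\,\PP(M>s)^2$ for $s>0$;
\item[(b)] $\E\sup_{h\in H}|\sum_i\theta_ih_iY_i|\le\E M$ whenever $|\theta_i|\le1$;
\item[(c)] $\E\sup_{h\in H}\big|\sum_i|h_i|Y_i\big|\le2\,\E M$.
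\end{itemize}
\end{theorem}

By iterating (a), if $M<\infty$ almost surely, then
\begin{equation}\label{exp-tail}
\E M<\infty\quad\text{and}\quad\PP(M>s)\le2\exp\big(-cs/(b+\E M)\big).
\end{equation}
We write $\eps Y$ for the family obtained by multiplying the $Y_v$ by independent random signs. If $Y$ is independent and centered, and $\hat Y$ is an independent copy, then symmetrization \cite[Lemma 6.3]{LT} and Jensen's inequality give
\begin{equation}\label{symm}
\E M^*(\eps Y)\le2\,\E M^*(Y)\le2\,\E M^*(Y-\hat Y).
\end{equation}

\begin{lemma}\label{lem-levy}
Let $Y$ be independent and symmetric. If $F\subset\TT$ is finite and $L$ is the set of its maximal elements, then $\E\max_{v\in F}|S_v|\le2\,\E\max_{v\in L}|S_v|$.
\end{lemma}

\begin{proof}
List $F$ by non-decreasing generation. The event that $v$ is the first vertex in the list with $|S_v|>s$ depends only on generations up to $|v|$. Choose $w\in L$ with $v\pless w$. The variable $S_w-S_v$ is symmetric and independent of these generations, so $|S_w|>s$ with conditional probability at least $1/2$. Sum over $v$ and integrate over $s$.
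\end{proof}

For $I\subset\TT$, set $s(I):=(\sum_{v\in I}\E Y_v^2)^{1/2}$.

\begin{lemma}\label{lem-V}
Suppose that $|Y_v|\le b$ for all $v$, and write $p=2^n$.
\begin{itemize}
\item[(a)] $V_n(I)\le2p\max\{b,s(I)\}$ and $s(I)\le\sqrt p\,\max\{b,V_n(I)\}$.
\item[(b)] If $\Lambda_n(I,t)\le p$, then $\sum_{v\in I}\PP(|Y_v|>t)\le2e^{-p}$.
\item[(c)] Let $Y$ be independent and symmetric, and let $I$ be a segment with $\Lambda_n(I,t)>p$. Then, with probability at least $e^{-4p}$, some segment $I'\subset I$ satisfies $|\sum_{v\in I'}Y_v|>t/4$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) For $t=2p\max\{b,s(I)\}$, the inequality $\cosh x\le1+x^2$ on $[0,1]$ gives $\Lambda_n(I,t)\le1$. For $t>\max\{b,V_n(I)\}$, we have
\[
p\ge\Lambda_n(I,t)\ge\sum_{v\in I}\log(1+2\E Y_v^2/t^2)\ge s(I)^2/t^2 .
\]

(b) We have $e^p\ge e^{\Lambda_n(I,t)}\ge1+(\cosh2p-1)\sum_{v\in I}\PP(|Y_v|>t)$, and $(e^p-1)/(\cosh2p-1)\le2e^{-p}$ for $p\ge1$.

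(c) We may take $t=1$. Truncating the variables at $\pm1$ changes neither $\Lambda_n(I,1)$ nor the event in question, so we may assume $|Y_v|\le1$. Let $\theta$ be the probability of this event. Add the variables along $I$, restarting each time the current sum exceeds $1/4$, and let $K$ be the number of restarts. Then $\PP(K\ge j)\le\theta^j$ and $\sum_{v\in I}Y_v\le(5K+1)/4$. If $\theta<e^{-4p}$, we get by symmetry
\[
e^{\Lambda_n(I,1)}=\E\exp\Big(2p\sum_{v\in I}Y_v\Big)\le e^{p/2}\sum_{j\ge0}(e^{5p/2}\theta)^j\le\frac{e^{p/2}}{1-e^{-3/2}}<e^p,
\]
a contradiction.
\end{proof}

For $\mu\in\MM$ and $w:\TT\to[0,\infty)$, Fubini's theorem gives
\begin{equation}\label{fubini}
\int\sum_{v\in\xi}\frac{w(v)}{\mu(v)}\,d\mu(\xi)=\sum_{v\in\TT}w(v).
\end{equation}

\begin{lemma}\label{lem-meas}
\emph{(a)} If $\nu$ is a measure on $\partial\TT$ of mass at most $1$ and $N\ge1$, then $\{v:\nu(v)>1/N\}$ is covered by at most $N$ rays.

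\emph{(b)} If $w:\TT\to[0,\infty)$ is summable, there is a probability measure $\nu$ on $\partial\TT$ such that $\sum_{v\in\xi}w(v)/\nu(v)\le\sum_{v\in\TT}w(v)$ for every $\xi$, with the convention $0/0=0$.
\end{lemma}

\begin{proof}
(a) The set is closed under taking ancestors, and its antichains have fewer than $N$ elements. So it has fewer than $N$ maximal chains.

(b) Let $\bar w(v):=\sum_{u\pmore v}w(u)$. Starting from $\nu(\rho)=1$, divide $\nu(v)$ among the children of $v$ in proportion to $\bar w$, and arbitrarily if $\bar w$ vanishes on all of them. If $v'$ is a child of $v$ with $\bar w(v')>0$, then
\[
\frac{w(v)}{\nu(v)}=\frac{\bar w(v)}{\nu(v)}-\frac{\bar w(v')}{\nu(v')}.
\]
If $\bar w(v')=0$, the same holds with $\le$. Summing along $\xi$ gives the bound $\bar w(\rho)$.
\end{proof}

\subsection{The upper bound}

\begin{proposition}\label{prop-upper}
Let $\mu\in\MM$, and let $Y$ be centered and independent along rays, with $|Y_v|\le1$. There are random variables $\zeta_k\ge0$, with $\E\zeta_0\le C$ and $\zeta_k\downarrow0$ almost surely, such that the following holds. If $k\ge0$ and $\xi$ satisfy
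\begin{equation}\label{hyp}
V_n(B_n(\xi))\le2^{n+1}\quad\text{for all }n\ge k,
\end{equation}
then
\begin{equation}\label{upper}
\sup_{v\in\xi}\Big|\sum_{u\pless v,\ \ell(u)\ge k}Y_u\Big|\le C\,\Phi^{(k)}_\mu(\xi)+33\sup_{\ell(v)\ge k}|Y_v|+\zeta_k .
\end{equation}
Moreover, almost surely, $\sum_{v\in\xi}Y_v$ converges for every $\xi$ with $\Phi_\mu(\xi)<\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1: splitting the summands.} For $v$ of level $n$, let $t_v$ be the least number $2^i$, with $i\ge-n$ an integer, which is strictly larger than $V_n(\{u\pless v:\ell(u)=n\})$. Put $D_{n,t}:=\{v:\ell(v)=n,\ t_v=t\}$. The numbers $t_v$ are non-decreasing along each block, and by their definition
\begin{equation}\label{piece}
\Lambda_n(\xi\cap D_{n,t},t)\le2^n\quad\text{for every ray }\xi .
\end{equation}
Call $v$ \emph{big} if $|Y_v|>t_v$. At level $n$, only the $n$ values $t<1$ can produce big vertices. Hence Lemma \ref{lem-V}(b) gives, for every ray,
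\begin{equation}\label{beta}
\sum_{v\in\xi,\ \ell(v)\ge n}\PP(v\text{ is big})\le\beta_n:=\sum_{j\ge n}2je^{-2^j}\le C(n+1)e^{-2^n}.
\end{equation}
Let $Y_v'':=Y_v\one(v\text{ is big})$, $Y'_v:=Y_v-Y_v''$ and $Z_v:=Y'_v-\E Y'_v$. Then
\[
Y_v=Z_v+Y''_v-\E Y''_v,\qquad\sum_{v\in\xi,\ \ell(v)\ge k}|\E Y''_v|\le\beta_k .
\]

\emph{Step 2: the small summands.} Let $U_n$ be the supremum of
\[
\frac1t\Big|\sum_{u\pless v,\ u\in D_{n,t}}Z_u\Big|
\]
over $v\in D_{n,t}$ and the $2n+3$ values $t=2^{-n},\dots,2^{n+2}$. By symmetrization and convexity, $\E e^{\pm\lambda Z_u}\le\E\cosh(2\lambda Y'_u)$. The vertices of level $n$ lie on at most $N_{n+1}=\exp(32\cdot2^n)$ rays, by Lemma \ref{lem-meas}(a). On each of these rays, apply Doob's inequality with $\lambda=2^n/t$ and use \eqref{piece}. We obtain
\[
\PP(U_n>s)\le2(2n+3)\exp\big(2^n(33-s)\big).
\]
So the variables $e_n:=2^{n+3}(U_n-34)_+$ satisfy $\sum_n\E e_n\le C$.

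Assume \eqref{hyp} and let $n\ge k$. On $B_n(\xi)$ we have both $t_v\le2^{n+2}$ and $t_v\le2V_n(B_n(\xi))+2^{-n}$. Summing a geometric series in $t$, we see that all partial sums of $Z$ along $B_n(\xi)$ are bounded in absolute value by
\begin{equation}\label{small}
68\big(2V_n(B_n(\xi))+2^{-n}\big)+e_n .
\end{equation}

\emph{Step 3: exceptional vertices.} For $\ell(v)>n$, let
\[
j_n(v):=\inf\Big\{t>0:\sum_{u\pless v,\ \ell(u)>n}\frac{\PP(|Y_u|>t)}{\mu(u)}\le N_{n+1}\Big\}.
\]
Then $j_n(v)\le J_{n+1,\ell(v)}(\xi)$ whenever $v\in\xi$. By \eqref{fubini}, for every $t>0$,
\begin{equation}\label{count}
\sum_{v:\ \ell(v)>n,\ j_n(v)<t}\PP(|Y_v|>t)\le N_{n+1}.
\end{equation}
Call a big vertex $v$ \emph{exceptional} if, for some $n$, it has at least $33$ big strict ancestors of level at least $n$ and one of the following holds:
\begin{itemize}
\item[(i)] $\ell(v)=n$;
\item[(ii)] $\ell(v)>n$ and $|Y_v|>2j_n(v)+2^{-n}$.
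\end{itemize}
Fix $n$. By \eqref{beta}, the condition on the ancestors has probability at most $\beta_n^{33}$, and it is independent of $Y_v$. The expected number of big vertices of level $n$ is at most $N_{n+1}\beta_n$. In case (ii), the largest power $t$ of $2$ strictly below $|Y_v|$ satisfies $j_n(v)<t$ and $2^{-n}\le t<1$. By \eqref{count}, the expected number of vertices satisfying (ii) is thus at most $nN_{n+1}$. Therefore the expected number of exceptional vertices in the whole tree is at most
\[
\sum_{n\ge0}(\beta_n+n)N_{n+1}\beta_n^{33}\le C\sum_{n\ge0}(n+1)^{34}e^{-2^n}\le C .
\]
Let $\mathcal N_k$ be the number of exceptional vertices of level at least $k$.

\emph{Step 4: the big summands.} Let $w_1,w_2,\dots$ be the successive big vertices of level at least $k$ on a ray $\xi$, and write $\ell_i=\ell(w_i)$. If $i>33$ and $w_i$ is not exceptional, the choice $n=\ell_{i-33}$ shows that
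\[
\ell_{i-33}<\ell_i\quad\text{and}\quad|Y_{w_i}|\le2J_{\ell_{i-33}+1,\,\ell_i}(\xi)+2^{-\ell_{i-33}} .
\]
When such $i$ run through one residue class modulo $33$, the intervals $[\ell_{i-33}+1,\ell_i]$ are non-empty and disjoint. Hence
\begin{equation}\label{big}
\sum_i|Y_{w_i}|\le33\sup_{\ell(v)\ge k}|Y_v|+\mathcal N_k+66\big(\Phi^{(k)}_\mu(\xi)+2^{-k}\big).
\end{equation}
Together with \eqref{small}, this proves \eqref{upper} with $\zeta_k:=\sum_{n\ge k}e_n+\mathcal N_k+\beta_k+C2^{-k}$.

Finally, let $\Phi_\mu(\xi)<\infty$, so that \eqref{hyp} holds for large $k$. If $\ell$ is unbounded on $\xi$, all blocks are finite, and \eqref{small} and \eqref{big} give convergence on the event $\{\zeta_0<\infty\}$. If $\ell$ is bounded on $\xi$, then $\xi$ is one of the countably many atoms of $\mu$. In this case $s(\xi)<\infty$ by Lemma \ref{lem-V}(a), so the series along $\xi$ converges almost surely.
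\end{proof}

\subsection{Construction of the measure}

Call $Y$ \emph{normalized} if it is independent and symmetric, $|Y_v|\le1$ for all $v$, and $\E M^*(Y)\le1$. Let $Y$ be normalized. If $s^2:=\E S_v^2\ge1$, then $\E S_v^4\le4s^4$, and H\"older's inequality gives $\E|S_v|\ge s/2$. Thus $s(\xi)\le2$ for every ray. By Lemma \ref{lem-V}(a), for all $\mu$ and $\xi$,
\begin{equation}\label{crude}
V_n(B_n(\xi))\le2^{n+2},\qquad J_{n,n'}(\xi)\le1,\qquad\Phi_\mu(\xi)\le\Phi^{(k)}_\mu(\xi)+2^{k+3}.
\end{equation}
Define the potential
\[
m(u):=\E\sup_{v\pmore u}(S_v-S_u).
\]
Since the summands are centered, $m$ is non-increasing along rays, and $0\le m\le1$.

\begin{lemma}\label{lem-flat}
Let $Y$ be normalized, $u\in\TT$, $x>0$, and
\[
A(u,x):=\{v\pmore u: m(v)\ge m(u)-x\}.
\]
There is a ray $\gamma$ such that
\[
\E\sup_I\Big|\sum_{v\in I}Y_v\Big|\le8x,
\]
where $I$ runs over all segments contained in $W:=A(u,x)\setminus\gamma$.
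\end{lemma}

\begin{proof}
Write $A=A(u,x)$; it is a subtree with root $u$. Start at $u$ and move to a child in $A$ for as long as this is possible. Let $\gamma$ be a ray containing this path. Every finite subset of $A$ is contained in a finite subtree $F\subset A$, rooted at $u$, whose set $L$ of maximal elements meets $\gamma$. Fix such an $F$.

Let $v^*$ maximize $S_v$ over $v\in L$, with ties broken in a fixed order. It is independent of the summands at the strict descendants of the vertices of $L$. Continuing optimally from $v^*$, we get
\[
m(u)\ge\E\max_{v\in L}(S_v-S_u)+\E\,m(v^*).
\]
As $m(v^*)\ge m(u)-x$, it follows that $\E\max_{v\in L}(S_v-S_u)\le x$.

Let $S'_v:=S_v(Y\one_W)$. For $v\in A$, this is the conditional expectation of $S_v-S_u$ given $(Y_w)_{w\in W}$. Hence $\E\max_LS'_v\le x$. Since $L$ meets $\gamma$, where $S'$ vanishes, both $\max_LS'_v$ and $\max_L(-S'_v)$ are non-negative. By symmetry, $\E\max_L|S'_v|\le2x$. Lemma \ref{lem-levy} and monotone convergence give $\E\sup_A|S'_v|\le4x$. The sum over a segment in $W$ is a difference of two values of $S'$ on $A$, and the lemma follows.
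\end{proof}

\begin{lemma}\label{lem-key}
Let $Y$ be normalized, $n\ge0$, and let $R$ be a finite non-empty set of rays. Let $\pi(v)$ be the last vertex of $[R]$ on the path from $\rho$ to $v$, and put
\[
\delta(v):=64\big(m(\pi(v))-m(v)+2^{1-n}\big).
\]
There is a set of rays $R'\supset R$ with $\#R'\le4^n\exp(2^{n+2})\,\#R$ such that:
\begin{itemize}
\item[(a)] $\sum_{v\notin[R']}\PP(|Y_v|>\delta(v))\le4^n\,\#R$;
\item[(b)] $V_n(I)\le\delta(v)$ for every segment $I$ which is disjoint from $[R']$ and ends at $v$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $p=2^n$. First fix a pair $(u,x)$, and let $\gamma$ and $W$ be as in Lemma \ref{lem-flat}. With probability at least $1/2$, all sums over segments in $W$ are at most $16x$ in absolute value. Consequently, if each of several independent events forces one such sum to exceed $16x$ in absolute value, their probabilities add up to at most $\log2$. In particular,
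\begin{equation}\label{onepair}
\sum_{v\in W}\PP(|Y_v|>16x)\le1 .
\end{equation}
Call a segment $I\subset W$ \emph{heavy} if $\Lambda_n(I,64x)>p$. By Lemma \ref{lem-V}(c), a family of disjoint heavy segments has at most $e^{4p}\log2$ members. Take a maximal such family. Let $R(u,x)$ consist of $\gamma$ and of one ray containing each member. By maximality,
\begin{equation}\label{light}
V_n(I)\le64x\quad\text{for every segment }I\subset A(u,x)\setminus[R(u,x)].
\end{equation}

Now let $G:=\{i2^{-n}:1\le i\le2^n\}$. We use all pairs $(u,x)$ in which $x\in G$ and $u$ is, for some $y\in G$, the first vertex with $m(u)\le y$ on some ray of $R$. There are at most $4^n\#R$ such pairs. Let $R'$ be the union of $R$ and of the corresponding sets $R(u,x)$. It has the stated size, because $2+e^{4p}\log2\le e^{4p}$.

Let $v\notin[R']$. Choose the least $y\in G$ with $y\ge m(\pi(v))$, and the first vertex $u\pless\pi(v)$ with $m(u)\le y$. Then choose the least $x\in G$ with $x\ge m(u)-m(v)$. This is one of our pairs, $v\in A(u,x)$, and $64x\le\delta(v)$. Summing \eqref{onepair} over the pairs gives (a). A segment as in (b) lies strictly after $\pi(v)$, hence in $A(u,x)$, and so \eqref{light} gives (b).
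\end{proof}

We apply the lemma at every level. Let $\mu\in\MM$ and $n\ge3$, and suppose that $R_n$ is a set of rays with
\begin{equation}\label{Rn}
\#R_n\le2N_{n-2},\qquad\{v:\ell(v)<n-2\}\subset[R_n].
\end{equation}
Let $R'_n$ and $\delta_n$ be given by Lemma \ref{lem-key} for $R=R_n$, and set
\[
w_n(v):=\PP(|Y_v|>\delta_n(v))\,\one(v\notin[R'_n]).
\]
These objects depend only on $Y$, $n$ and $R_n$. Since $N_{n-2}=\exp(2^{n+2})=N_n^{1/4}$,
\begin{equation}\label{Ln}
\max\Big\{\#R_n',\ \sum_vw_n(v)\Big\}\le L_n:=2\cdot4^nN_n^{1/2}.
\end{equation}
Say that a ray $\xi$ is \emph{$n$-good} if
\begin{equation}\label{good}
\ell(v)<n\ \text{ for all }v\in\xi\cap[R_n'],\qquad\text{and}\qquad\sum_{v\in\xi}\frac{w_n(v)}{\mu(v)}\le N_n .
\end{equation}
For $k\ge1$, put $y_k(\xi):=\inf\{m(v):v\in\xi,\ \ell(v)<k\}$. This sequence is non-increasing and takes values in $[0,1]$.

\begin{lemma}\label{lem-good}
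Let $Y$ be normalized and $k\ge3$, and suppose that \eqref{Rn} holds for all $n\ge k$. Then, for every $\xi$,
\[
\Phi^{(k)}_\mu(\xi)\le C\big(y_{k-2}(\xi)+2^{-k}\big)+\sum_{n\ge k}2^{n+3}\,\one(\xi\text{ is not $n$-good}).
\]
\end{lemma}

\begin{proof}
Let $v\in\xi$ with $k\le n\le\ell(v)\le n'$. By \eqref{Rn}, the last ancestor of $v$ in $[R_n]$ has potential at most $y_{n-2}$, while $m(v)\ge y_{n'+1}$. Hence
\[
\delta_n(v)\le\Delta_{n,n'}:=64\big(y_{n-2}-y_{n'+1}+2^{1-n}\big).
\]
If $\xi$ is $n$-good, then \eqref{good} gives $J_{n,n'}(\xi)\le\Delta_{n,n'}$. Lemma \ref{lem-key}(b) gives $V_n(B_n(\xi))\le\Delta_{n,n}$, by monotone convergence if the block is infinite.

If the intervals $[n_i,n_i']\subset[k,\infty)$ are disjoint, each integer belongs to at most three of the intervals $[n_i-2,n_i']$. By telescoping,
\[
\sum_i\Delta_{n_i,n_i'}\le64\big(3y_{k-2}+2^{2-k}\big).
\]
This bounds the terms of both series whose first index $n$ is good. By \eqref{crude}, every other $n$ contributes at most $2^{n+2}+1$.
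\end{proof}

\begin{proposition}\label{prop-constr}
Let $Y^1,Y^2,\dots$ be normalized families. There is a single $\mu\in\MM$ such that, for each $j$, the quantities attached to $Y^j$ satisfy
\[
\Phi^{(k)}_\mu(\xi)\le C\big(y_{k-2}(\xi)+2^{-k}\big)\qquad(k\ge j+2,\ \xi\in\partial\TT).
\]
In particular, they satisfy $\sup_\xi\Phi_\mu(\xi)\le C2^j$.
\end{proposition}

\begin{proof}
Put $\theta_n:=1/(4N_{n-2})$ for $n\ge3$ and $\theta_2:=1-\sum_{n\ge3}\theta_n$. We define probability measures $\lambda_n$ by induction and take $\mu:=\sum_{n\ge2}\theta_n\lambda_n$. Let $\lambda_2\in\MM$ be arbitrary. For $n\ge3$, use Lemma \ref{lem-meas}(a) to choose a set $R_n$ of at most $2N_{n-2}$ rays covering
\[
\Big\{v:\sum_{2\le i<n}\theta_i\lambda_i(v)>\frac1{2N_{n-2}}\Big\}.
\]
For each $j\le n-2$, form $R'_n$ and $w_n$ from $Y^j$ and $R_n$. Take the uniform measure on $R_n'$ and the measure attached to $w_n$ by Lemma \ref{lem-meas}(b). Let $\lambda_n$ be the average of the $2(n-2)$ measures so obtained.

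Since $\sum_{i\ge n}\theta_i\le1/(2N_{n-2})$, the final measure $\mu$ satisfies \eqref{Rn}. Each of the measures averaged in $\lambda_n$ is at most $8nN_n^{1/4}\mu$. Fix $j\le n-2$. By \eqref{Ln}, the numbers $1/\mu(v)$ for $v\in[R'_n]$ and the sums $\sum_{v\in\xi}w_n(v)/\mu(v)$ are all at most
\[
8nN_n^{1/4}L_n=16n\,4^nN_n^{3/4}<N_n .
\]
So every ray is $n$-good for $Y^j$ when $n\ge j+2$. We conclude by Lemma \ref{lem-good} and \eqref{crude}.
\end{proof}

\begin{proposition}\label{prop-two}
Let $Y$ be independent and centered, with $|Y_v|\le b$. For $i=1,2$,
\[
\Gamma_i\le C\big(b+\E M^*(Y)\big)\qquad\text{and}\qquad\E M^*(Y)\le C(b+\Gamma_i).
\]
The second inequality requires only independence along rays.
\end{proposition}

\begin{proof}
For the first inequality, \eqref{symm} and scaling allow us to assume that $Y$ is normalized. Proposition \ref{prop-constr} then gives $\Gamma_1\le C$. Next let $\mu\in\MM$ be arbitrary, and choose sets $R_n$ satisfying \eqref{Rn} by Lemma \ref{lem-meas}(a). A ray violating the first condition in \eqref{good} passes through the first vertex of level at least $n$ on some ray of $R'_n$. Such rays have total measure at most $L_n/N_n$. By \eqref{fubini} and Markov's inequality, the same bound holds for the rays violating the second condition. Lemma \ref{lem-good} with $k=3$ and \eqref{crude} yield
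\[
\int\Phi_\mu\,d\mu\le C+\sum_{n\ge3}2^{n+4}L_n/N_n\le C .
\]

For the second inequality with $i=1$, fix $\mu$ with $\sup_\xi\Phi_\mu(\xi)<\infty$ and scale so that $b+\sup_\xi\Phi_\mu(\xi)=1$. Then \eqref{upper} applies to every ray with $k=0$, and $\E M^*(Y)\le C$.

For $i=2$, scale so that $b+2\Gamma_2=1$. Given a ray $\xi$, take a measure in $\MM$ with mass at least $1/2$ at $\xi$. For this measure $B_0(\xi)=\xi$, so that $V_0(\xi)\le2\Gamma_2\le1$. By Lemma \ref{lem-V}(a), $s(\xi)\le1$, and hence \eqref{hyp} holds with $k=0$ for every measure and every ray. Let $F\subset\TT$ be finite, and fix a ray through each of its vertices. Let $\xi^*$ be the ray attached to the vertex at which $|S_v|$ is largest on $F$. Choose $\mu\in\MM$ dominating half the law of $\xi^*$. By \eqref{upper},
\[
\E\max_{v\in F}|S_v|\le C\,\E\,\Phi_\mu(\xi^*)+C\le2C\,\Gamma_2+C .
\]
Letting $F$ increase to $\TT$ completes the proof.
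\end{proof}

\section{More general summands}

\subsection{Reduction to the bounded case}
Let $X$ be independent, and let $\bar X$ and $Y$ be as in the Introduction. The family $Y-\hat Y$ in \eqref{symm} is the difference of two independent copies of $\bar X$. By \eqref{exp-tail} and \eqref{symm},
\begin{equation}\label{integ}
M^*(\bar X)<\infty\ \text{a.s.}\quad\Longrightarrow\quad\E M^*(\eps Y)\le2\,\E M^*(Y)\le2\,\E M^*(Y-\hat Y)<\infty .
\end{equation}
The next lemma reduces convergence along all rays to boundedness. Call a set $K\subset\partial\TT$ \emph{tame} if $M^*(\bar X\one_{[K]})<\infty$ almost surely. By the zero-one law, this supremum is otherwise almost surely infinite. Subsets of tame sets are tame.

\begin{lemma}\label{lem-tame}
Either $\partial\TT$ is a countable union of tame sets, or almost surely $S_v(\bar X)$ is unbounded along some ray.
\end{lemma}

\begin{proof}
Let $\partial\TT_v$ be the set of rays through $v$. Let $O$ be the union of those $\partial\TT_v$ which are countable unions of tame sets; then $O$ is itself such a union. Suppose that $K:=\partial\TT\setminus O$ is not empty. For $v\in[K]$, the set $K\cap\partial\TT_v$ is not tame, since otherwise $\partial\TT_v\subset O$. So, almost surely, for every $v\in[K]$ the sums are unbounded on the descendants of $v$ in $[K]$. On this event we can choose $v_1\pless v_2\pless\cdots$ in $[K]$ with $|S_{v_i}(\bar X)|>i$.
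\end{proof}

\subsection{Proofs of Theorem \ref{thm-three} and Theorem \ref{thm-quant}}

\begin{proof}[Proof of Theorem \ref{thm-three}]
In (1) and (2) we scale so that $a=1/2$. Then $|Y_v|\le1$.

(1) Along any ray, the series of $X$ converges if and only if that of $\bar X$ does, because in either case their terms eventually coincide. Sufficiency thus follows from Proposition \ref{prop-upper}.

For the converse, suppose that it is not almost sure that some ray diverges. By Lemma \ref{lem-tame}, $\partial\TT=\bigcup_jK_j$ with $K_j$ tame. By \eqref{integ}, the family $Y^j:=c_j\,\eps Y\one_{[K_j]}$ is normalized for some $c_j>0$. Take $\mu$ from Proposition \ref{prop-constr}. On a ray $\xi\in K_j$ we have $|Y^j_v|=c_j|Y_v|$, and so $\Phi_\mu(\xi)<\infty$. By Proposition \ref{prop-upper}, almost surely the series of $Y$ converges along every ray. If the series of means diverged along some ray, then \eqref{series} would almost surely diverge along it. Hence \eqref{three} holds.

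(2) Assume the stated conditions. Given $t>0$, choose $k$ with $\sup_\xi\Phi^{(k)}_\mu(\xi)<t$. Then $J_{k,n'}(\xi)<t$ for all $n'$ and $\xi$, so \eqref{fubini} gives
\[
\sum_{\ell(v)\ge k}\PP(|Y_v|>t)\le N_k .
\]
By the Borel--Cantelli lemma, $\sup_{\ell(v)\ge k}|Y_v|\to0$ almost surely as $k\to\infty$. Thus the left side of \eqref{upper} tends to $0$ uniformly in $\xi$. For fixed $k$, the vertices of level less than $k$ lie on finitely many rays, and the series of $Y$ converges along each of them. The uniform Cauchy criterion follows for $Y$, and then for $\bar X$. In particular, $|\bar X_v|<a$ outside a finite set, so the series of $X$ converges uniformly too.

Conversely, suppose that \eqref{series} converges uniformly. Then $X_v=\bar X_v$ outside a finite set, so the series of $\bar X$ and of $Y-\hat Y$ converge uniformly and are bounded. Let the superscript $>q$ denote restriction to the vertices with $|v|>q$. By \eqref{symm}, \eqref{integ} and dominated convergence,
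\begin{equation}\label{tail}
\E M^*(\eps Y^{>q})\le2\,\E M^*\big((Y-\hat Y)^{>q}\big)\longrightarrow0\qquad(q\to\infty).
\end{equation}
Apply Proposition \ref{prop-constr} to a normalized multiple of $\eps Y$. By \eqref{tail}, its potential satisfies $\max_{|v|=q}m(v)\to0$. For fixed $q$ and large $k$, all vertices of generation $q$ have level less than $k$. Hence $\sup_\xi y_k(\xi)\to0$. So $\Phi_\mu$ is bounded and $\sup_\xi\Phi_\mu^{(k)}(\xi)\to0$. By the preceding paragraph the series of $Y$ converges uniformly, and therefore so does the series of means.

(3) If $M^*(X)<\infty$, then $\sup_v|X_v|<\infty$, and independence gives $a>0$ with $\sum_v\PP(|X_v|>a)<\infty$. For any such $a$, almost surely $M^*(X)$ and $M^*(\bar X)$ are finite or infinite together. By \eqref{integ}, $M^*(\bar X)<\infty$ almost surely if and only if $\E M^*(Y)<\infty$ and $\sup_v|\E S_v(\bar X)|<\infty$. By Proposition \ref{prop-two}, $\E M^*(Y)<\infty$ if and only if $\Gamma_1<\infty$.
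\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-quant}]
Let $0<t<a$. If $\PP(\sup_v|X_v|>t)\ge1/2$, then $\E\sup_v|X_v|\ge t/2$. Otherwise, consider for each $v$ the event that $v$ is the only vertex with $|X_v|>t$. These events are disjoint, and independence gives
\[
\E\sup_v|X_v|\ge\frac12\sum_v\E(|X_v|-t)_+\ge\frac t2 .
\]
Since $\sup_v|X_v|\le2M^*(X)$, we get $a\le4\,\E M^*(X)$. Also $\sup_v|\E S_v(X)|\le\E M^*(X)$.

If $a<\infty$, then $\sum_v\E|X_v-\bar X_v|\le a$ by monotone convergence. Therefore $\E M^*(X-\E X-Y)\le2a$. It follows that $\E M^*(X)$ is comparable, up to numerical constants, to
\[
a+\sup_v|\E S_v(X)|+\E M^*(Y).
\]
It remains to apply Proposition \ref{prop-two} with $b=2a$.
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor-sph}]
$(3)\Longrightarrow(2)$. If $\Phi<\infty$, then $\Phi_\mu^{(k)}\to0$. Indeed, if the tails of $J_\mu$ stayed above a positive number, we could concatenate families of intervals and obtain $J_\mu=\infty$. So Theorem \ref{thm-three}(2) applies. It is clear that (2) implies (1) and boundedness.

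$(1)\Longrightarrow(3)$. The subtrees rooted in one generation are finite in number, and their summands have the same law. If $M^*(\bar X)=\infty$ almost surely, the sums are therefore almost surely unbounded in every subtree. This produces an unbounded ray as in Lemma \ref{lem-tame}, contrary to (1). Hence $M^*(\bar X)<\infty$, and $\Phi\le\Gamma_2<\infty$ by \eqref{integ} and Proposition \ref{prop-two}. The series of means converges by Theorem \ref{thm-three}(1).

For symmetric summands, boundedness implies (1) by parts (3) and (1) of Theorem \ref{thm-three}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-comp}]
The conditions in Theorems \ref{thm-three} and \ref{thm-quant} involve only the laws of the individual summands. The proofs of sufficiency and of the upper bound on $\E M^*$ use only independence along rays.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-two}]
Let $u$ be the last ancestor of $v$ in $\TT$ with $\tilde\sigma(u)>\tilde\sigma(v)$. Then $S_v(X^\sigma)=\tilde\sigma(v)(S_v(X)-S_u(X))$, where the last term is absent if there is no such $u$. Moreover $\tilde\sigma(v)\le\min\{2\sigma(v),\sigma(u)\}$. In the other direction, summing over the components met by the path from $\rho$ to $v$ gives $|S_v(X)|\le2M^*(X^\sigma)/\tilde\sigma(v)$. Hence
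\[
\tfrac13M^*(X^\sigma)\le\sup_v\sigma(v)|S_v(X)|\le2M^*(X^\sigma).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm-wave}}
Identify the $2^d$-ary tree with the tree of dyadic cubes $P=2^{-j}(k+[0,1)^d)$ contained in $[0,1)^d$, so that $|P|=j$ is the generation. For a function $h$ vanishing outside $[0,1)^d$, write $h_P(x):=h(2^jx-k)$. The implication $(2)\Longrightarrow(1)$ is obvious.

\medskip
$(3)\Longrightarrow(2)$. By Corollary \ref{cor-sph}, the series on the tree converges uniformly. Truncate all coefficients at an arbitrary height $a>0$, and let $\bar F_N$ be the resulting sums. Uniform convergence on the tree implies $\sum_j2^{dj}\PP(|X_{j,0}|>a)<\infty$. So, almost surely, the truncation changes only finitely many of the terms that do not vanish on the unit cube. Let $M_q$ be the expected supremum of the truncated tree sums restricted to the generations $j>q$. By \eqref{tail}, $M_q\to0$. We claim that
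\begin{equation}\label{wave-up}
\E\sup_{N>q}\|\bar F_N-\bar F_q\|_\infty\le C_\psi(M_q+a).
\end{equation}
Given this, $\lim_q\sup_{N,N'\ge q}\|F_N-F_{N'}\|_\infty$ has expectation at most $2C_\psi a$. As $a$ is arbitrary, (2) follows.

For $k'\in\Z^d$, put $h:=\psi(\cdot+k')\one_{[0,1)^d}$ and $X_P:=\bar X_{j,k-k'}\one(j>q)$. Then $\bar F_N-\bar F_q$ is the sum of the functions $\sum_{|P|\le N}X_Ph_P$ over finitely many $k'$. Fix one $k'$. By H\"older continuity, $h=\sum_{i\ge0}h^i$, where $h^i$ is constant on the cubes of generation $i$ and $\|h^i\|_\infty\le C_\psi2^{-\eta i}$ for some $\eta>0$.

Fix $i$. If $P'$ lies $i$ generations below $P$, let $X'_{P'}$ be the constant value of $X_Ph^i_P$ on $P'$, and let $X'$ vanish on the generations before $i$. The family $X'$ is independent along rays, and
\[
\sup_N\Big\|\sum_{|P|\le N}X_Ph^i_P\Big\|_\infty=M^*(X').
\]
By Corollary \ref{cor-comp} and Theorem \ref{thm-LT}(b), $\E M^*(X')$ is at most $C_\psi2^{-\eta i}$ times the expected maximum of $2^{di}$ independent copies of $M^*((X_P))$. By \eqref{exp-tail}, this expected maximum is at most $C(1+di)(M_q+a)$. Summing over $i$ proves \eqref{wave-up}.

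\medskip
$(1)\Longrightarrow(3)$. Choose an integer $r\ge0$ and $k_0\in\Z^d$ such that $h(x):=\psi(2^rx-k_0)$ is supported in $(0,1)^d$. Put $X_P:=X_{j+r,\,2^rk+k_0}$. The function $G_N:=\sum_{|P|\le N}X_Ph_P$ is the average of $F_{N+r}$ and of the sum obtained from it by reversing the signs of all other coefficients. So $\sup_N\|G_N\|_\infty<\infty$ almost surely, and in particular $\sup_P|X_P|<\infty$. Truncation at a suitable height then changes only finitely many $X_P$. By \eqref{exp-tail} and Theorem \ref{thm-LT}(c),
\begin{equation}\label{wave-low}
\sup_N\E\Big\|\sum_{|P|\le N}\bar X_P|h_P|\Big\|_\infty<\infty .
\end{equation}

Let $x(\xi)$ be the point common to the closures of the cubes of the ray $\xi$. Then $h_P(x(\xi))=0$ unless $P\in\xi$. Let $g$ be a Haar-distributed automorphism of the rooted tree, independent of the coefficients. The norm in \eqref{wave-low} equals
\[
\sup_\xi\Big|\sum_{P\in\xi,\ |P|\le N}\bar X_{gP}\,\big|h_{gP}(x(g\xi))\big|\Big| .
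\]
The family $(\bar X_{gP})$ has the law of $(\bar X_P)$ and is independent of $g$. For $P\in\xi$, given $gP$, the point $x(g\xi)$ is uniformly distributed in $gP$. Hence $\E|h_{gP}(x(g\xi))|=\|h\|_1$. Averaging over $g$ by Jensen's inequality, we deduce from \eqref{wave-low} that
\[
\sup_N\E\max_{|P|=N}|S_P(\bar X)|<\infty .
\]
By Lemma \ref{lem-levy}, $M^*((\bar X_P))$ is almost surely finite, and so is $M^*((X_P))$. The family $(X_P)$ has the law of the summands in (3) on a subtree rooted in generation $r$. The sums on the whole tree are therefore bounded, and Corollary \ref{cor-sph} gives $\Phi<\infty$. \qed

\section{Appendix: Proof of the claims in Remark \ref{rem-ex}}

(a) All vertices have level $0$, and $J_\mu\le2a$. By Lemma \ref{lem-V}(a), $V_\mu<\infty$ if and only if $\sum_v\operatorname{Var}\bar X_v<\infty$. With our truncation, Kolmogorov's remaining condition $\sum_v\PP(|X_v|>a)<\infty$ follows from the other two, which force $\bar X_v\to0$ almost surely.

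\medskip
(b) Put $s_n^2:=\sum_{v\in B_n(\xi)}\alpha_v^2$. Since $|Y_v|\le|X_v|$ and $\log\E\cosh(\lambda X_v)=\lambda^2\alpha_v^2/2$, we have $V_n(B_n(\xi))\le2^{(n+1)/2}s_n$. If $t>9\cdot2^{j/2}s_j$, then, as $xe^{-x}$ decreases for $x\ge1$,
\[
\sum_{v\in B_j(\xi)}\frac{\PP(|X_v|>t)}{\mu(v)}\le N_{j+1}\sum_{v\in B_j(\xi)}e^{-t^2/2\alpha_v^2}\le N_{j+1}\,e^{-t^2/2s_j^2}\le e^{-8\cdot2^j}.
\]
Hence $J_{n,n'}(\xi)\le9\max_{n\le j\le n'}2^{j/2}s_j$, and $\Phi_\mu(\xi)\le C\sum_n2^{n/2}s_n$.

Conversely, let $\Phi_\mu(\xi)<\infty$. Each $s_n$ is finite by Lemma \ref{lem-V}(a). For large $n$, take any $t$ with $V_n(B_n(\xi))<t<a$. Lemma \ref{lem-V}(b) and the exponential Chebyshev inequality give
\[
\PP\Big(\Big|\sum_{v\in B_n(\xi)}X_v\Big|>t\Big)\le4e^{-2^n}.
\]
This sum is Gaussian with variance $s_n^2$, so $2^{n/2}s_n\le Ct$. Thus $\sum_n2^{n/2}s_n<\infty$.

On the $q$-ary tree with the uniform measure, $B_n$ consists, for $n\ge1$, of the generations $k$ with $2^{n+4}\le k\log q<2^{n+5}$. By Cauchy condensation, \eqref{Q} is equivalent to $\sum_n2^{n/2}(\sum_{j\ge n}s_j^2)^{1/2}<\infty$. Since $s_n\le(\sum_{j\ge n}s_j^2)^{1/2}\le\sum_{j\ge n}s_j$, this is equivalent to $\sum_n2^{n/2}s_n<\infty$.

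\medskip
(c) Take $a=1$. For $i\ge6$, generation $2^i$ has level $n=i-5$, and its summands are non-zero with probability less than $\exp(-2^{n+1})$. Hence $V_n(B_n)=0$ for $n\ge1$. For $v$ in this generation,
\[
\PP(|X_v|>t)/\mu(v)=2^{2^{i/2}}\,\one(\alpha_i>t).
\]
For large $n$, the numbers $2^{2^{i/2}}$ with $i\le2n+9$ have sum at most $N_n$, while the one with $i=2n+10$ exceeds $N_n$. So $J_{n,n'}=\alpha_{2n+10}$ if $n'\ge2n+5$, and $J_{n,n'}=0$ otherwise. The left endpoints of disjoint intervals with non-zero values must at least double, and the choice $n_{i+1}=2n_i+6$ is allowed. Therefore $J_\mu<\infty$ if and only if $\sum_i\alpha_{2^i}<\infty$, that is, if and only if $\sum_i\alpha_i/i<\infty$.

\end{document}
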